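\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{definition}
\newtheorem{nn}{}[section]

\newcommand{\M}{\mathcal{M}_{g}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\E}{\mathbb{E}_{\mathrm{WP}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Genus-independent bounds for the K\"ahler--Einstein metric \\
on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\M$ be the moduli space of compact Riemann surfaces of genus $g$, and let
$\omega_{\KE}$ be its complete K\"ahler--Einstein metric. By a theorem of Liu, Sun, and Yau,
$\omega_{\KE}$ is equivalent to the Teichm\"uller metric, with constants depending on $g$.
We determine the behavior of $\omega_{\KE}$ for large $g$ outside an arbitrarily small
fraction of $\M$. There, $\omega_{\KE}$ is equivalent to the Weil--Petersson metric
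$\omega_{\WP}$ with constants independent of $g$, it differs from
$\frac{13}{12\pi}\omega_{\WP}$ by a tensor of bounded Hilbert--Schmidt norm, and its
distortion relative to the Teichm\"uller metric has exact order $\sqrt{g}$. We also prove
that the K\"ahler--Einstein and Weil--Petersson probability measures are mutually contiguous.
\end{abstract}

\section{Introduction}

\begin{nn}\label{1.1}
\textbf{Statement of results.}
Let $g\geq 3$, and let $\M$ be the moduli orbifold of compact Riemann surfaces of genus $g$.
Its dimension is $N:=3g-3$. Let $\omega_{\KE}$ be the complete K\"ahler form on $\M$ with
$\mathrm{Ric}(\omega_{\KE})=-\omega_{\KE}$, and let $\omega_{\WP}$ be the Weil--Petersson
form, normalized to have cohomology class $2\pi^{2}\kappa_{1}$. Their volume forms define
probability measures $\PP_{\KE}$ and $\PP_{\WP}$ on $\M$, and we write $\E$ for the mean
value with respect to $\PP_{\WP}$. At each point of $\M$, we denote by
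$\beta_{1},\ldots,\beta_{N}>0$ the eigenvalues of $\omega_{\KE}$ with respect to
$\frac{13}{12\pi}\omega_{\WP}$.

The form $\omega_{\KE}$ is defined by a Monge--Amp\`ere equation in $N$ variables. Yau's
problem of comparing it with the classical metrics has been solved for each fixed genus, by
methods which leave open what happens as $g\rightarrow\infty$. Our main result is the following.

\emph{There is an absolute constant $C$ such that for all $g\geq 3$ we have
\begin{align}
\label{1}
\E\bigg(\sum_{j=1}^{N}\big(\beta_{j}-1-\log\beta_{j}\big)\bigg)\leq C,
\end{align}
and such that every measurable set $A\subseteq\M$ of positive measure satisfies
\begin{align}
\label{2}
\PP_{\KE}(A)\leq C\,\PP_{\WP}(A)^{1/4},\qquad
\PP_{\WP}(A)\leq\frac{C}{\log\big(2/\PP_{\KE}(A)\big)}\,.
\end{align}}

The $3g-3$ summands in \eqref{1} are non-negative and vanish only for $\beta_{j}=1$. Thus,
outside a set of measure $\varepsilon$, the two metrics are equivalent with constants
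depending only on $\varepsilon$, and all but boundedly many of the $\beta_{j}$ are close to
$1$. We deduce that, outside a set of measure $\varepsilon$, the Teichm\"uller norm
$\Vert\cdot\Vert_{T}$ satisfies
\begin{align}
\label{3}
\min_{v\neq 0}\frac{\Vert v\Vert_{\KE}}{\Vert v\Vert_{T}}\asymp_{\varepsilon}1,\qquad
\max_{v\neq 0}\frac{\Vert v\Vert_{\KE}}{\Vert v\Vert_{T}}\asymp_{\varepsilon}\sqrt{g}
\end{align}
on each tangent space. By \eqref{2}, a property holds with probability tending to one for
K\"ahler--Einstein random surfaces if and only if it does so for Weil--Petersson random surfaces.

These are statements in measure. For the comparison with $\omega_{\WP}$ this is unavoidable,
as we show in section~7. We do not decide whether $\omega_{\KE}$ is equivalent at \emph{every}
point, uniformly in $g$, to an explicit complete metric such as $-\mathrm{Ric}(\omega_{\WP})$.
\end{nn}

\begin{nn}\label{1.2}
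\textbf{Related results.}
The existence of $\omega_{\KE}$ is due to Cheng--Yau \cite{CY80} and Mok--Yau \cite{MY83}.
Liu, Sun, and Yau \cite{LSY04}, \cite{LSY05} proved that it is equivalent to the Teichm\"uller
metric, to $-\mathrm{Ric}(\omega_{\WP})$, and to McMullen's metric \cite{Mc00}; see also Yeung
\cite{Ye05}. These comparisons are made for a fixed genus. We are not aware of an earlier
comparison of $\omega_{\KE}$ with $\omega_{\WP}$, or of their volume forms, that is uniform
in $g$.

The constant $13/(12\pi)$ is familiar from the Weil--Petersson side. It occurs in the local
index theorem of Zograf and Takhtajan \cite{ZT87}, and Takhtajan and Teo \cite{TT06} proved
that the Weil--Petersson metric of the universal Teichm\"uller space is Einstein with constant
$-13/(12\pi)$. Bounds for the Weil--Petersson Ricci curvature of $\M$ that are uniform in $g$
were given by Teo \cite{Te09} and by Bridgeman and Wu \cite{BW21}. Our task is to pass from
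such information to the solution of the Monge--Amp\`ere equation without losing a factor
depending on the dimension.

The probabilistic input is Mirzakhani's integration formula \cite{Mi07}, together with the
volume estimates of \cite{Mi13} and \cite{MZ15}. Gradients of length functions are controlled
by a pointwise bound for the Bergman kernel of quadratic differentials, which we take from
Friedman, Jorgenson, and Kramer \cite{FJK13}; a bound of the same shape is proved in \cite{BW21}.
\end{nn}

\begin{nn}\label{1.3}
\textbf{Outline of the paper.}
Section~2 collects the results that we quote. In section~3 we bound the Selberg zeta value
$Z_{X}(2)$ and the determinant of the Weil--Petersson Ricci tensor in terms of one pants
decomposition of $X$. Section~4 shows that these bounds have mean values bounded independently
of $g$. We prove \eqref{1} and \eqref{3} in section~5, and \eqref{2} in section~6. Section~7
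shows that \eqref{1} is optimal up to the value of $C$.
\end{nn}

\section{Background material}

The constants implied by $\ll$, $\asymp$, and $O(\cdot)$ are absolute, unless a subscript
indicates otherwise. All integrals and intersection numbers are taken in the orbifold sense.

\begin{nn}\label{2.1}
\textbf{Hyperbolic surfaces.}
Let $X=\Gamma\backslash\mathbb{H}$ be a compact hyperbolic surface of genus $g$. We denote by
$\mathcal{P}$ the set of its unoriented primitive closed geodesics, and by $\ell_{\gamma}$ the
length of $\gamma\in\mathcal{P}$. For $x\in X$, let $r(x)$ be the length of a shortest
non-contractible loop based at $x$. Such a loop is simple. If $\sigma\in\Gamma$ has translation
length $\ell$ and $z\in\mathbb{H}$ has distance $d$ from its axis, then
\begin{align}
\label{4}
\sinh\big(\dist(z,\sigma z)/2\big)=\sinh(\ell/2)\cosh(d).
\end{align}
In particular, $\log\sinh(r/2)$ is a $1$-Lipschitz function on $X$.

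We use the following consequences of the collar theorem (see \cite{Bu92}, Chapter~4). The
geodesics $\gamma\in\mathcal{P}$ with $\ell_{\gamma}\leq 1$ are simple and pairwise disjoint,
and $r=\ell_{\gamma}$ along each of them. The components of $\{r<1\}$ are annuli around such
geodesics. A point $z\in\mathbb{H}$ is moved a distance at most $1$ by $O(1/\min(1,r(z)))$
elements of $\Gamma$. Comparing areas, we therefore have
\begin{align}
\label{5}
\#\{\sigma\in\Gamma\,\vert\,\dist(z,\sigma z)\leq L\}\ll\frac{e^{L}}{\min(1,r(z))}\,.
\end{align}
\end{nn}

\begin{nn}\label{2.2}
\textbf{Quadratic differentials.}
The cotangent space of $\M$ at $X$ is the space of holomorphic quadratic differentials
$f(z)\,dz^{2}$. We write $\Vert f\Vert_{p}$ for the $L^{p}$-norm of
$\vert f(z)\vert\,\mathrm{Im}(z)^{2}$ with respect to hyperbolic area. The Teichm\"uller norm
is dual to $\Vert\cdot\Vert_{1}$. Up to an absolute factor, the Weil--Petersson norm is dual
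to $\Vert\cdot\Vert_{2}$. For an orthonormal basis $f_{1},\ldots,f_{N}$, we put
\begin{align*}
S(z):=\sum_{j=1}^{N}\vert f_{j}(z)\vert^{2}\,\mathrm{Im}(z)^{4}.
\end{align*}
Proposition~4.1 of \cite{FJK13}, for weight $4$, gives
$S(z)\ll\sum_{\sigma\in\Gamma}e^{-2\dist(z,\sigma z)}$. By \eqref{5}, it follows that
\begin{align}
\label{6}
S(z)\ll\frac{1}{\min(1,r(z))}\,.
\end{align}
\end{nn}

\begin{nn}\label{2.3}
\textbf{Three K\"ahler forms.}
We normalize $d^{c}$ so that $dd^{c}=\frac{i}{2\pi}\partial\bar{\partial}$, and we put
\begin{align*}
\omega:=\frac{13}{24\pi^{2}}\,\omega_{\WP},\qquad
\eta:=\frac{1}{2\pi}\,\omega_{\KE},\qquad
\tau:=-\frac{1}{2\pi}\,\mathrm{Ric}(\omega_{\WP}).
\end{align*}
The form $\tau$ is positive (see \cite{Wo86}), and the $\beta_{j}$ are the eigenvalues of
$\eta$ with respect to $\omega$. We introduce the smooth functions
\begin{align*}
u:=\log\frac{\eta^{N}}{\omega^{N}}=\sum_{j=1}^{N}\log\beta_{j},\qquad
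J:=\frac{\tau^{N}}{\omega^{N}},\qquad h:=-\log Z_{X}(2),
\end{align*}
where $Z_{X}(s)$ is the Selberg zeta function of $X$. Explicitly,
\begin{align}
\label{7}
h=\sum_{\gamma\in\mathcal{P}}F(\ell_{\gamma}),\qquad
F(\ell):=-2\sum_{k=2}^{\infty}\log\big(1-e^{-k\ell}\big),
\end{align}
so that $h>0$. The local index theorem \cite{ZT87} states that $\omega$ is the first Chern
form of the Quillen metric on the determinant of the bundle of quadratic differentials. Up to
a constant, the squared Quillen norm is the squared $L^{2}$-norm divided by $Z_{X}(2)$. This
gives the first of the identities
\begin{align}
\label{8}
\tau=\omega+dd^{c}h,\qquad\eta=\tau+dd^{c}u,
\end{align}
and the second one is the Einstein equation.
\end{nn}

\begin{nn}\label{2.4}
\textbf{Behavior at the boundary.}
Let $\delta$ be the boundary class of the Deligne--Mumford compactification
$\overline{\mathcal{M}}_{g}$, and let $\lambda=(\kappa_{1}+\delta)/12$ be the Hodge class.
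The logarithmic canonical class
\begin{align*}
K+\delta=13\lambda-\delta=\frac{13}{12}\Big(\kappa_{1}+\frac{\delta}{13}\Big)
\end{align*}
is ample by \cite{CH88}. In a chart in which the boundary is $t_{1}\cdots t_{m}=0$, the
densities of $\eta^{N}$ and $\omega^{N}$ are comparable to
\begin{align*}
\prod_{i=1}^{m}\frac{1}{\vert t_{i}\vert^{2}\,\vert\log\vert t_{i}\vert\vert^{2}}
\qquad\text{and}\qquad
\prod_{i=1}^{m}\frac{1}{\vert t_{i}\vert^{2}\,\vert\log\vert t_{i}\vert\vert^{3}}\,,
\end{align*}
by \cite{LSY04} and \cite{Ma76}, respectively. The constants here depend on $g$ and on the
chart, but we need only two qualitative consequences. The first is that
\begin{align}
\label{9}
\{u\leq t\}\subseteq\M\quad\text{is compact for every }t\in\mathbb{R}.
\end{align}
The second is that
\begin{align}
\label{10}
\int_{\M}\eta^{N}=\int_{\M}\tau^{N},\qquad
\int_{\M}\eta\wedge\omega^{N-1}\leq(K+\delta)\Big(\frac{13}{12}\kappa_{1}\Big)^{N-1},\qquad
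\int_{\M}\omega^{N}=\Big(\frac{13}{12}\kappa_{1}\Big)^{N}.
\end{align}
To see this, pass to a finite Galois cover with smooth compactification \cite{Lo94}. The
volume forms $\eta^{N}$ and $\omega^{N}$ define metrics on $K+\delta$ with curvature forms
$\eta$ and $\tau$. Their local weights are bounded above and have at worst $\log\log$
singularities. Hence $\eta$ and $\tau$ extend to closed positive currents in the class
$K+\delta$ with full Monge--Amp\`ere mass $(K+\delta)^{N}$ (see \cite{GZ07}). The form $\omega$
extends to a closed positive current with continuous potentials in the class
$\frac{13}{12}\kappa_{1}$ (see \cite{Wo85}), which gives the last equality. The inequality
holds because the non-pluripolar product of closed positive currents in K\"ahler classes has
mass at most the intersection number of these classes (see \cite{BEGZ10}).
\end{nn}

\begin{nn}\label{2.5}
\textbf{Length functions.}
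For $\gamma\in\mathcal{P}$, we view $\ell_{\gamma}$ as a function on Teichm\"uller space. By
Wolpert \cite{Wo08}, the function $-1/\ell_{\gamma}$ is plurisubharmonic, i.e.,
\begin{align}
\label{11}
dd^{c}\ell_{\gamma}\geq\frac{2}{\ell_{\gamma}}\,d\ell_{\gamma}\wedge d^{c}\ell_{\gamma}.
\end{align}
For a harmonic Beltrami differential $\mu$, the first variation formula for length gives
$\vert d\ell_{\gamma}(\mu)\vert\leq\int_{\gamma}\vert\mu\vert\,ds$. We also have
$\vert\mu(z)\vert^{2}\leq S(z)\Vert\mu\Vert_{L^{2}}^{2}$. Thus \eqref{6} yields
\begin{align}
\label{12}
\mathrm{tr}_{\omega}\big(d\ell_{\gamma}\wedge d^{c}\ell_{\gamma}\big)\ll
\frac{\ell_{\gamma}^{2}}{r_{\gamma}},\qquad\text{where}\quad
r_{\gamma}:=\min\Big(1,\,\min_{x\in\gamma}r(x)\Big).
\end{align}
\end{nn}

\begin{nn}\label{2.6}
\textbf{Weil--Petersson volumes.}
Let $V_{p,n}(L_{1},\ldots,L_{n})$ be the Weil--Petersson volume of the moduli space of
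surfaces of genus $p$ with geodesic boundary components of lengths $L_{1},\ldots,L_{n}$. We
put $V_{p,n}:=V_{p,n}(0,\ldots,0)$ and $V_{g}:=V_{g,0}$. From \cite{Mi13}, we quote
\begin{align}
\label{13}
V_{p,n}(L_{1},\ldots,L_{n})\leq e^{(L_{1}+\ldots+L_{n})/2}\,V_{p,n},\qquad
V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}=\big(1+O(1/g)\big)V_{g},
\end{align}
and $V_{p-1,n+4}\leq V_{p,n+2}$ for $n\geq 0$. By \cite{MZ15} and Stirling's formula, we have
$V_{p,n}\asymp_{n}v(2p-2+n)$, where
\begin{align*}
v(\chi):=(4\pi^{2}/e)^{\chi}\,\chi^{\chi-1}.
\end{align*}
Using the preceding inequality to reduce to $n\leq 3$, we obtain, uniformly in $p$ and $n$,
\begin{align}
\label{14}
V_{p,n}\ll v(2p-2+n),\qquad V_{g}\gg v(2g-2).
\end{align}

A multicurve is a possibly empty set of pairwise disjoint simple closed geodesics. The
topological types of multicurves correspond to stable graphs $G$ of genus $g$. The edges $e$
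of $G$ are the curves, and its vertices $i$ are the complementary pieces, of genus $p_{i}$
with $n_{i}$ boundary components. For a measurable function $f\geq 0$, Mirzakhani's
integration formula \cite{Mi07} reads
\begin{align}
\label{15}
\E\bigg(\sum_{\mathcal{C}\text{ of type }G}\,\prod_{\alpha\in\mathcal{C}}f(\ell_{\alpha})\bigg)
=\frac{1}{V_{g}\,\vert\mathrm{Aut}(G)\vert}\int\prod_{i}V_{p_{i},n_{i}}(\ell^{(i)})
\prod_{e}f(\ell_{e})\,\ell_{e}\,d\ell_{e}.
\end{align}
Here each $\ell_{e}$ runs through $(0,\infty)$, and $\ell^{(i)}$ lists the boundary lengths
of the $i$-th piece.
\end{nn}

\section{Pointwise analysis}

We list the simple closed geodesics of $X$ by increasing length, and we retain each one that
is disjoint from all those retained before. This produces a multicurve $\mathcal{S}$, in fact
a pants decomposition. It contains all $\gamma\in\mathcal{P}$ with $\ell_{\gamma}\leq 1$.
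Every simple closed geodesic $\gamma\notin\mathcal{S}$ crosses some $\alpha\in\mathcal{S}$
with $\ell_{\alpha}\leq\ell_{\gamma}$. We put
\begin{align*}
n(L):=\#\{\alpha\in\mathcal{S}\,\vert\,\ell_{\alpha}\leq L\}.
\end{align*}

\begin{nn}\label{3.1}
\textbf{Lemma.} \emph{{\rm(a)} For $R\geq 1$, the set $\{x\in X\,\vert\,1\leq r(x)\leq R\}$
can be covered by $O(Re^{R/2}\,n(R))$ balls of radius $1$ with centers in this set.}

\emph{{\rm(b)} If $r(x)\geq 1$, then the number of $\gamma\in\mathcal{P}$ with
$\ell_{\gamma}\leq L$ that meet the ball of radius $1$ around $x$ is $O(e^{L-r(x)/2})$.}
\begin{proof}
(a) Suppose that $r(x)\leq R$. A shortest loop at $x$ is freely homotopic to a simple closed
geodesic $\gamma$ with $\ell_{\gamma}\leq R$. If $\gamma\in\mathcal{S}$, then \eqref{4} gives
$\ell_{\gamma}\cosh(\dist(x,\gamma))\leq e^{R/2}$. Otherwise, $\gamma$ crosses some
$\alpha\in\mathcal{S}$ with $\ell_{\alpha}\leq R$. Then the loop meets $\alpha$ as well, so
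that $\dist(x,\alpha)\leq R/2$. In both cases, there is an $\alpha\in\mathcal{S}$ with
\begin{align*}
\ell_{\alpha}\leq R\qquad\text{and}\qquad\ell_{\alpha}\cosh(\dist(x,\alpha))\leq Re^{R/2}.
\end{align*}
The $d$-neighborhood of $\alpha$ has area at most $2\ell_{\alpha}\sinh(d)$. Hence the
$1$-neighborhood of the set in question has area $O(Re^{R/2}\,n(R))$. Now choose a maximal
$1$-separated subset of the set in question. The open balls of radius $1/2$ around its points
are disjoint embedded discs, which proves (a).

(b) Let $z\in\mathbb{H}$ be a lift of $x$. Distinct geodesics as in the statement give distinct
points $\sigma z\neq z$ with $\dist(z,\sigma z)\leq L+2$. Suppose that two orbit points have
distances $d_{1},d_{2}\in(d-1/2,d]$ from $z$, where $d\geq r(x)$, and subtend the angle
$\theta$ at $z$. By the law of cosines,
\begin{align*}
\cosh(r(x))\leq\cosh(d_{1}-d_{2})+2\sinh(d_{1})\sinh(d_{2})\sin^{2}(\theta/2).
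\end{align*}
Since $r(x)\geq 1$, this implies $\theta\gg e^{r(x)/2-d}$. Thus the shell contains
$O(e^{d-r(x)/2})$ orbit points, and (b) follows by summing over the shells.
\end{proof}
\end{nn}

\begin{nn}\label{3.2}
\textbf{Proposition.} \emph{For every $X\in\M$, we have}
\begin{align*}
\sum_{\substack{\gamma\in\mathcal{P}\\\ell_{\gamma}>1}}
\frac{\ell_{\gamma}^{2}\,e^{-2\ell_{\gamma}}}{r_{\gamma}}\ll
\sum_{\alpha\in\mathcal{S}}e^{-6\ell_{\alpha}/5}.
\end{align*}
\begin{proof}
For each integer $L\geq 2$, we divide the geodesics with $L-1<\ell_{\gamma}\leq L$ into three
classes.

(i) Suppose that $r_{\gamma}<1$. The geodesic $\gamma$ is not contained in one of the annuli
forming $\{r<1\}$, so it passes through a point with $r=1$. By Lemma~\ref{3.1}, there are
$O(e^{L}n(1))$ such geodesics. Since $\log\sinh(r/2)$ is $1$-Lipschitz, each of them satisfies
$r_{\gamma}\gg e^{-L/2}$. This class contributes $O(L^{2}e^{-L/2}\,n(1))$.

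(ii) Suppose that $r_{\gamma}=1$ and that $\gamma$ passes through a point with $r\leq L/2$.
By Lemma~\ref{3.1} with $R=L/2$, there are $O(Le^{5L/4}\,n(L/2))$ such geodesics. This class
contributes $O(L^{3}e^{-3L/4}\,n(L/2))$.

(iii) Suppose that $r>L/2$ everywhere on $\gamma$. Then $r_{\gamma}=1$. Moreover, $\gamma$ is
simple, because a self-intersection would give a non-contractible loop of length at most $L/2$.
Hence $\gamma$ equals or crosses some $\alpha\in\mathcal{S}$ with $\ell_{\alpha}\leq L$. The
points with $r>L/2$ on these curves $\alpha$ can be covered by $O(L\,n(L))$ unit balls centered
at such points. By Lemma~\ref{3.1}~(b), the class has $O(Le^{3L/4}\,n(L))$ elements, and it
contributes $O(L^{3}e^{-5L/4}\,n(L))$.

We now sum over $L$. A given $\alpha\in\mathcal{S}$ is counted in (i) only if
$\ell_{\alpha}\leq 1$, in (ii) only if $L\geq 2\ell_{\alpha}$, and in (iii) only if
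$L\geq\ell_{\alpha}$. Its total contribution is therefore
$O((1+\ell_{\alpha})^{3}e^{-5\ell_{\alpha}/4})=O(e^{-6\ell_{\alpha}/5})$.
\end{proof}
\end{nn}

\begin{nn}\label{3.3}
\textbf{Proposition.} \emph{There is an absolute constant $C_{0}$ such that the function
\begin{align*}
f_{0}(\ell):=C_{0}\big(1+\ell^{-3/2}\big)e^{-6\ell/5}
\end{align*}
satisfies, for every $X\in\M$,}
\begin{align*}
h(X)\leq\sum_{\alpha\in\mathcal{S}}f_{0}(\ell_{\alpha}),\qquad
J(X)^{3/2}\leq\prod_{\alpha\in\mathcal{S}}\big(1+f_{0}(\ell_{\alpha})\big).
\end{align*}
\begin{proof}
Expanding the logarithms in \eqref{7}, we find
\begin{align*}
\ell F(\ell)=2\sum_{m=1}^{\infty}\frac{\varphi(m\ell)}{m^{2}},\qquad
\varphi(x):=\frac{xe^{-x}}{e^{x}-1}\,.
\end{align*}
The function $\varphi$ is smooth on $[0,\infty)$, and both $\varphi$ and $\varphi''$ are
$O((1+x)e^{-2x})$. Since $(\ell F)''=2\sum_{m\geq 1}\varphi''(m\ell)$, we obtain
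\begin{align}
\label{16}
F(\ell)\ll\big(1+\ell^{-1}\big)e^{-2\ell},\qquad
\frac{(\ell F)''(\ell)}{\ell}\leq C_{1}\big(1+\ell^{-2}\big)e^{-2\ell}
\end{align}
with an absolute constant $C_{1}>0$. The bound for $h$ follows from the first estimate and
Proposition~\ref{3.2}, because the geodesics of length at most $1$ belong to $\mathcal{S}$.

Next, since $F'<0$, inequalities \eqref{11} and \eqref{16} give
\begin{align*}
dd^{c}F(\ell_{\gamma})\leq\Big(F''(\ell_{\gamma})+\frac{2F'(\ell_{\gamma})}{\ell_{\gamma}}\Big)
d\ell_{\gamma}\wedge d^{c}\ell_{\gamma}\leq a_{\gamma},\qquad
a_{\gamma}:=C_{1}\big(1+\ell_{\gamma}^{-2}\big)e^{-2\ell_{\gamma}}\,
d\ell_{\gamma}\wedge d^{c}\ell_{\gamma}.
\end{align*}
The series \eqref{7} converges locally uniformly on Teichm\"uller space, and by \eqref{12} so
does $\sum_{\gamma}a_{\gamma}$. From \eqref{8}, we thus get
\begin{align*}
0<\tau\leq\omega+\sum_{\gamma\in\mathcal{P}}a_{\gamma}
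\end{align*}
in the sense of currents. As both sides are continuous, this holds pointwise.

Each $a_{\gamma}$ is semipositive of rank at most one. For Hermitian matrices $B\geq 1$ and
$a\geq 0$ with $\mathrm{rank}(a)\leq 1$, we have
\begin{align*}
\det(B+a)=\det(B)\big(1+\mathrm{tr}(B^{-1}a)\big)\leq\det(B)\big(1+\mathrm{tr}(a)\big).
\end{align*}
Therefore $J\leq\prod_{\gamma}(1+\mathrm{tr}_{\omega}a_{\gamma})$. If $\ell_{\gamma}\leq 1$,
then $r_{\gamma}=\ell_{\gamma}$, and \eqref{12} gives
$\mathrm{tr}_{\omega}a_{\gamma}\ll 1/\ell_{\gamma}$. If $\ell_{\gamma}>1$, it gives
$\mathrm{tr}_{\omega}a_{\gamma}\ll\ell_{\gamma}^{2}e^{-2\ell_{\gamma}}/r_{\gamma}$. By
Proposition~\ref{3.2}, there is an absolute constant $C_{2}$ with
\begin{align*}
J\leq\prod_{\substack{\alpha\in\mathcal{S}\\\ell_{\alpha}\leq 1}}\frac{C_{2}}{\ell_{\alpha}}
\cdot\prod_{\alpha\in\mathcal{S}}\exp\big(C_{2}\,e^{-6\ell_{\alpha}/5}\big).
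\end{align*}
Raising this to the power $3/2$ gives the second bound, if $C_{0}$ is large enough.
\end{proof}
\end{nn}

\section{Bounds for mean values}

\begin{nn}\label{4.1}
\textbf{Proposition.} \emph{Let $f\geq 0$ be measurable with
$a:=\int_{0}^{\infty}f(\ell)\,\ell e^{\ell}\,d\ell<\infty$. Then, uniformly in $g$, we have
\begin{align*}
\E\bigg(\sum_{\mathcal{C}}\,\prod_{\alpha\in\mathcal{C}}f(\ell_{\alpha})\bigg)=O_{a}(1),
\end{align*}
where $\mathcal{C}$ runs through all multicurves on $X$.}
\begin{proof}
By \eqref{15} and \eqref{13}, a stable graph $G$ with $k$ edges and $q$ vertices contributes
at most
\begin{align*}
\frac{a^{k}}{V_{g}\,\vert\mathrm{Aut}(G)\vert}\prod_{i=1}^{q}V_{p_{i},n_{i}}.
\end{align*}
We put $\chi:=2g-2$ and $\chi_{i}:=2p_{i}-2+n_{i}\geq 1$. Then
\begin{align*}
\sum_{i=1}^{q}\chi_{i}=\chi,\qquad\sum_{i=1}^{q}n_{i}=2k,\qquad n_{i}\leq\chi_{i}+2,\qquad
q\leq\chi.
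\end{align*}
After labeling the vertices, and the half-edges at each vertex, a graph is determined by the
pairs $(\chi_{i},n_{i})$ and by one of the $(2k-1)!!$ pairings of the half-edges. The labelings
are permuted by a group of order $q!\prod_{i}n_{i}!$, with stabilizers $\mathrm{Aut}(G)$. By
\eqref{14}, the graphs with $q$ vertices hence contribute at most
\begin{align}
\label{17}
\frac{C_{3}^{q}}{q!}\,\chi^{1-q}\sum_{\chi_{1}+\ldots+\chi_{q}=\chi}\,
\prod_{i=1}^{q}\Big(\frac{\chi_{i}}{\chi}\Big)^{\chi_{i}-1}
\sum_{\substack{0\leq n_{i}\leq\chi_{i}+2\\n_{1}+\ldots+n_{q}=2k\text{ even}}}
\frac{a^{k}\,(2k-1)!!}{n_{1}!\cdots n_{q}!}\,,
\end{align}
where $C_{3}$ is absolute and $(-1)!!:=1$.

To bound the inner sum, we put
\begin{align*}
x_{i}:=\frac{1}{2}\Big(\frac{\chi_{i}}{\chi}+\frac{1}{q}\Big),\qquad
m_{i}:=\min\Big(\frac{\chi}{\chi_{i}},q\Big)\geq 1.
\end{align*}
Then $\sum_{i}x_{i}=1$ and $1/x_{i}\leq 2m_{i}$, so the multinomial theorem gives
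\begin{align*}
\big((2k-1)!!\big)^{2}\leq(2k)!\leq\prod_{i=1}^{q}n_{i}!\,x_{i}^{-n_{i}}\leq
\prod_{i=1}^{q}n_{i}!\,(2m_{i})^{n_{i}}.
\end{align*}
Using $n_{i}\leq\chi_{i}+2$, we see that the inner sum in \eqref{17} is at most
\begin{align*}
A^{q}\prod_{i=1}^{q}m_{i}^{\chi_{i}/2+1},\qquad\text{where}\quad
A:=\sum_{n=0}^{\infty}\frac{(2a)^{n/2}}{\sqrt{n!}}<\infty.
\end{align*}
Thus \eqref{17} is at most
\begin{align}
\label{18}
\frac{(C_{3}A)^{q}}{q!}\,\chi^{1-q}\sum_{\chi_{1}+\ldots+\chi_{q}=\chi}
b_{\chi_{1}}\cdots b_{\chi_{q}},\qquad
b_{j}:=\Big(\frac{j}{\chi}\Big)^{j-1}\min\Big(\frac{\chi}{j},q\Big)^{j/2+1}.
\end{align}
We have $b_{1}\leq q^{3/2}$, $b_{2}\leq q$, $b_{3}\leq q^{1/2}$, and $b_{j}\leq 1$ for
$4\leq j\leq\chi$. Since $q\leq\chi$, this gives
\begin{align*}
\frac{1}{\chi}\sum_{j=1}^{\chi}b_{j}\leq\frac{3q^{3/2}}{\chi}+1\leq 4\sqrt{q}.
\end{align*}
In \eqref{18}, we bound $b_{\chi_{q}}$ by $q^{3/2}$ and sum freely over
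$\chi_{1},\ldots,\chi_{q-1}$. The mean value is then at most
\begin{align*}
\sum_{q=1}^{\infty}\frac{(C_{3}A)^{q}}{q!}\,q^{3/2}\,(4\sqrt{q})^{q-1}.
\end{align*}
This series converges, and its value depends only on $a$.
\end{proof}
\end{nn}

\begin{nn}\label{4.2}
\textbf{Corollary.} \emph{Uniformly in $g$, we have $\E(h)=O(1)$ and $\E(J^{3/2})=O(1)$.}
\begin{proof}
By Proposition~\ref{3.3}, both functions are at most
$\prod_{\alpha\in\mathcal{S}}(1+f_{0}(\ell_{\alpha}))$. Expanding this product gives a sum
over the subsets of $\mathcal{S}$, each of which is a multicurve. Since
$f_{0}(\ell)\,\ell e^{\ell}$ is integrable on $(0,\infty)$, Proposition~\ref{4.1} applies.
\end{proof}
\end{nn}

\section{Bounds for the metric}

\begin{nn}\label{5.1}
\textbf{Proposition.} \emph{At every point $X\in\M$, we have $u\geq -h$, that is,}
\begin{align*}
\omega_{\KE}^{N}\geq Z_{X}(2)\,\Big(\frac{13}{12\pi}\,\omega_{\WP}\Big)^{N}.
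\end{align*}
\begin{proof}
We use the maximum principle in the way that is standard for K\"ahler--Einstein metrics of
negative curvature. By \eqref{9} and $h>0$, the function $u+h$ attains its minimum at some
point $X_{0}\in\M$. By \eqref{8}, we have $\eta=\omega+dd^{c}(u+h)\geq\omega$ at $X_{0}$, and
hence $u(X_{0})\geq 0$. Therefore $u+h\geq u(X_{0})+h(X_{0})>0$ everywhere.
\end{proof}
\end{nn}

\begin{nn}\label{5.2}
\textbf{Theorem.} \emph{For all $g\geq 3$, we have}
\begin{align*}
\E\bigg(\sum_{j=1}^{N}\big(\beta_{j}-1-\log\beta_{j}\big)\bigg)\leq
\frac{\pi^{2}}{13}+\E(h)+O(1/g)=O(1).
\end{align*}
\begin{proof}
We have $\sum_{j}\beta_{j}=N\,\eta\wedge\omega^{N-1}/\omega^{N}$, so \eqref{10} gives
\begin{align*}
\E\bigg(\sum_{j=1}^{N}(\beta_{j}-1)\bigg)\leq
\frac{N}{13}\cdot\frac{\delta\cdot\kappa_{1}^{N-1}}{\kappa_{1}^{N}}\,.
\end{align*}
Recall that $V_{p,n}=(2\pi^{2}\kappa_{1})^{d}/d!$ on $\overline{\mathcal{M}}_{p,n}$, where
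$d=3p-3+n$. Under a gluing map, $\kappa_{1}$ pulls back to the sum of the classes $\kappa_{1}$
of the factors. Together with \eqref{13}, this yields
\begin{align*}
N\,\frac{\delta\cdot\kappa_{1}^{N-1}}{\kappa_{1}^{N}}=
\frac{2\pi^{2}}{V_{g}}\cdot\frac{1}{2}\bigg(V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}\bigg)
=\pi^{2}+O(1/g).
\end{align*}
On the other hand, $-\sum_{j}\log\beta_{j}=-u\leq h$ by Proposition~\ref{5.1}. Adding the two
estimates and applying Corollary~\ref{4.2} completes the proof.
\end{proof}
\end{nn}

\begin{nn}\label{5.3}
\textbf{Corollary.} \emph{For $\varepsilon>0$ and $g\geq 3$, there is a set $U\subseteq\M$
with $\PP_{\WP}(U)\geq 1-\varepsilon$ on which
\begin{align}
\label{19}
\omega_{\KE}\asymp_{\varepsilon}\omega_{\WP},\qquad
\sum_{j=1}^{N}(\beta_{j}-1)^{2}=O_{\varepsilon}(1),
\end{align}
and on which \eqref{3} holds. The implied constants do not depend on $g$.}
\begin{proof}
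By Theorem~\ref{5.2}, Corollary~\ref{4.2}, and Markov's inequality, there is a set $U$ of
measure at least $1-\varepsilon$ on which
\begin{align*}
h+\sum_{j=1}^{N}\big(\beta_{j}-1-\log\beta_{j}\big)\ll 1/\varepsilon.
\end{align*}
The function $\beta-1-\log\beta$ tends to infinity at both ends of $(0,\infty)$, and it is
comparable to $(\beta-1)^{2}$ on compact subintervals. This proves \eqref{19}.

Let $X\in U$. Since $h\geq F(\ell_{\gamma})$ for every $\gamma\in\mathcal{P}$, the systole of
$X$ is bounded below in terms of $\varepsilon$. By \eqref{6}, we get
$M:=\sup S=O_{\varepsilon}(1)$. In view of \eqref{19} and duality, \eqref{3} amounts to
\begin{align*}
\min_{f\neq 0}\frac{\Vert f\Vert_{1}}{\Vert f\Vert_{2}}\asymp_{\varepsilon}1,\qquad
\max_{f\neq 0}\frac{\Vert f\Vert_{1}}{\Vert f\Vert_{2}}\asymp_{\varepsilon}\sqrt{g},
\end{align*}
where $f$ runs through the holomorphic quadratic differentials on $X$. From
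$\Vert f\Vert_{2}^{2}\leq\Vert f\Vert_{1}\Vert f\Vert_{\infty}$ and the Cauchy--Schwarz
inequality, we have
\begin{align*}
M^{-1/2}\,\Vert f\Vert_{2}\leq\Vert f\Vert_{1}\leq\sqrt{4\pi(g-1)}\,\Vert f\Vert_{2}.
\end{align*}
It remains to show that both orders of magnitude are attained.

The mean value of $S$ on $X$ is $3/(4\pi)$, so we can choose $z$ with $S(z)\geq 3/(4\pi)$. The
reproducing kernel $K_{z}$ at $z$ satisfies $\Vert K_{z}\Vert_{2}^{2}=S(z)$. It is the
Poincar\'e series of the reproducing kernel of $\mathbb{H}$, which has pointwise norm
$\frac{3}{4\pi}\cosh^{-4}(\dist(z,\cdot)/2)$. Hence $\Vert K_{z}\Vert_{1}\leq 3$, and the
minimum is $O(1)$.

For the maximum, let $f=\sum_{j}\xi_{j}f_{j}$ with independent standard complex Gaussian
coefficients $\xi_{j}$. The expected value of $\Vert f\Vert_{2}$ is at most $\sqrt{N}$. The
expected value of $\Vert f\Vert_{1}$ is
$\frac{\sqrt{\pi}}{2}\int_{X}\sqrt{S}\geq\frac{\sqrt{\pi}}{2}M^{-1/2}N$. Thus some $f$
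satisfies $\Vert f\Vert_{1}\gg_{\varepsilon}\sqrt{g}\,\Vert f\Vert_{2}>0$.
\end{proof}
\end{nn}

\section{Bounds for the volume form}

\begin{nn}\label{6.1}
\textbf{Lemma.} \emph{We have $\E(e^{u})\asymp 1$. Moreover, for every regular value $t$ of
$u$, we have}
\begin{align*}
\E\big(e^{u}\,\mathbf{1}_{\{u\geq t\}}\big)\ll e^{-t/3}.
\end{align*}
\begin{proof}
By \eqref{10} and Corollary~\ref{4.2}, we have $\E(e^{u})=\E(J)\ll 1$. By Proposition~\ref{5.1}
and Jensen's inequality, we have $\E(e^{u})\geq\exp(-\E(h))\gg 1$.

The second assertion rests on the comparison principle for the Monge--Amp\`ere operator. By
\eqref{9}, the set $\{u\leq t\}$ is compact, and its boundary is smooth. Since $\eta$ and
$\tau$ are positive, \eqref{8} and Stokes' theorem give
\begin{align*}
\int_{\{u<t\}}\big(\eta^{N}-\tau^{N}\big)=
\int_{\{u=t\}}d^{c}u\wedge\sum_{j=0}^{N-1}\eta^{j}\wedge\tau^{N-1-j}\geq 0.
\end{align*}
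The forms $\eta^{N}$ and $\tau^{N}$ have the same total mass, so the opposite inequality holds
on $\{u\geq t\}$. Using the inequalities of H\"older and Markov and Corollary~\ref{4.2}, we
conclude that
\begin{align*}
\E\big(e^{u}\,\mathbf{1}_{\{u\geq t\}}\big)\leq\E\big(J\,\mathbf{1}_{\{u\geq t\}}\big)\leq
\E\big(J^{3/2}\big)^{2/3}\big(e^{-t}\,\E(e^{u})\big)^{1/3}\ll e^{-t/3}.
\end{align*}
\end{proof}
\end{nn}

\begin{nn}\label{6.2}
\textbf{Theorem.} \emph{For all $g\geq 3$ and every measurable set $A\subseteq\M$ of positive
measure, we have}
\begin{align*}
\PP_{\KE}(A)\ll\PP_{\WP}(A)^{1/4},\qquad
\PP_{\WP}(A)\ll\frac{1}{\log\big(2/\PP_{\KE}(A)\big)}\,.
\end{align*}
\begin{proof}
By Lemma~\ref{6.1}, we have $\PP_{\KE}(A)\asymp\E(e^{u}\mathbf{1}_{A})$, and therefore
\begin{align*}
\PP_{\KE}(A)\ll e^{t}\,\PP_{\WP}(A)+e^{-t/3}
\end{align*}
for every regular value $t$ of $u$. By Sard's theorem, we can choose $t$ within distance $1$
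of $-\frac{3}{4}\log\PP_{\WP}(A)$. This proves the first bound.

For $t>0$, Proposition~\ref{5.1} shows that $e^{u+t}\geq 1$ on $\{h\leq t\}$. By
Corollary~\ref{4.2}, we obtain
\begin{align*}
\PP_{\WP}(A)\leq\PP_{\WP}(h>t)+e^{t}\,\E\big(e^{u}\mathbf{1}_{A}\big)\ll
\frac{1}{t}+e^{t}\,\PP_{\KE}(A).
\end{align*}
The choice $t=\frac{1}{2}\log(2/\PP_{\KE}(A))$ proves the second bound.
\end{proof}
\end{nn}

\begin{nn}\label{6.3}
\textbf{Remark.} By Theorem~\ref{6.2}, Corollary~\ref{5.3} also holds with $\PP_{\KE}$ in
place of $\PP_{\WP}$. Likewise, every statement that holds for Weil--Petersson random surfaces
with probability tending to one carries over to $\PP_{\KE}$. For example, by the theorem of
Anantharaman and Monk \cite{AM25}, for every $\varepsilon>0$ the $\PP_{\KE}$-probability that
the first non-zero Laplace eigenvalue of $X$ exceeds $1/4-\varepsilon$ tends to one as
$g\rightarrow\infty$.
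\end{nn}

\section{Optimality of the bounds}

\begin{nn}\label{7.1}
\textbf{Proposition.} \emph{If $X\in\M$ has a simple closed geodesic $\gamma$, then
$\max_{j}\beta_{j}\gg 1/\ell_{\gamma}$ at $X$.}
\begin{proof}
On the Bers slice based at $X$, the complex translation length of $\gamma$ is a holomorphic
function $\mathcal{L}$ from Teichm\"uller space to the right half-plane. At the Fuchsian point
$X$, it satisfies $\mathcal{L}=\ell_{\gamma}$ and $d\mathcal{L}=\partial\ell_{\gamma}$. By
Yau's Schwarz lemma \cite{Ya78}, a holomorphic map from a complete K\"ahler manifold with Ricci
curvature at least $-1$ to the hyperbolic plane is Lipschitz with an absolute constant. Hence,
at $X$,
\begin{align*}
d\ell_{\gamma}\wedge d^{c}\ell_{\gamma}\ll\ell_{\gamma}^{2}\,\eta.
\end{align*}
The form on the left has rank one. By Riera's formula \cite{Ri05}, its non-zero eigenvalue with
respect to $\omega$ is $\gg\ell_{\gamma}$. The claim follows.
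\end{proof}
\end{nn}

\begin{nn}\label{7.2}
\textbf{Consequences.} By \cite{Mi13}, for every sufficiently small fixed $s>0$ and all large
$g$, the surfaces with systole at most $s$ have $\PP_{\WP}$-measure $\gg s^{2}$. On this set,
Proposition~\ref{7.1} gives $\max_{j}\beta_{j}\gg 1/s$. Therefore the left-hand side of
\eqref{1} is bounded below by a positive absolute constant for all large $g$, so its order of
magnitude is exactly $1$. For the same reason, the constants in \eqref{19} must tend to
infinity as $\varepsilon\rightarrow 0$. In particular, with fixed constants, the measure of
the exceptional set in Corollary~\ref{5.3} cannot tend to zero as $g\rightarrow\infty$.
\end{nn}

\begin{thebibliography}{99}
\bibitem{AM25}
N.~Anantharaman, L.~Monk: \emph{Friedman--Ramanujan functions in random hyperbolic geometry
and application to spectral gaps II.} Preprint, 2025.
\bibitem{BEGZ10}
S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi: \emph{Monge--Amp\`ere equations in big
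cohomology classes.} Acta Math. \textbf{205} (2010), 199--262.
\bibitem{BW21}
M.~Bridgeman, Y.~Wu: \emph{Uniform bounds on harmonic Beltrami differentials and
Weil--Petersson curvatures.} J. Reine Angew. Math. \textbf{770} (2021), 159--181.
\bibitem{Bu92}
P.~Buser: \emph{Geometry and spectra of compact Riemann surfaces.} Progress in Math.
\textbf{106}, Birkh\"auser, Boston, 1992.
\bibitem{CY80}
S.-Y.~Cheng, S.-T.~Yau: \emph{On the existence of a complete K\"ahler metric on non-compact
complex manifolds and the regularity of Fefferman's equation.} Comm. Pure Appl. Math.
\textbf{33} (1980), 507--544.
\bibitem{CH88}
M.~Cornalba, J.~Harris: \emph{Divisor classes associated to families of stable varieties,
with applications to the moduli space of curves.} Ann. Sci. \'Ecole Norm. Sup. \textbf{21}
(1988), 455--475.
\bibitem{FJK13}
J.S.~Friedman, J.~Jorgenson, J.~Kramer: \emph{Uniform sup-norm bounds on average for cusp
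forms of higher weights.} arXiv preprint, 2013.
\bibitem{GZ07}
V.~Guedj, A.~Zeriahi: \emph{The weighted Monge--Amp\`ere energy of quasiplurisubharmonic
functions.} J. Funct. Anal. \textbf{250} (2007), 442--482.
\bibitem{LSY04}
K.~Liu, X.~Sun, S.-T.~Yau: \emph{Canonical metrics on the moduli space of Riemann surfaces I.}
J. Differential Geom. \textbf{68} (2004), 571--637.
\bibitem{LSY05}
K.~Liu, X.~Sun, S.-T.~Yau: \emph{Canonical metrics on the moduli space of Riemann surfaces II.}
J. Differential Geom. \textbf{69} (2005), 163--216.
\bibitem{Lo94}
E.~Looijenga: \emph{Smooth Deligne--Mumford compactifications by means of Prym level
structures.} J. Algebraic Geom. \textbf{3} (1994), 283--293.
\bibitem{Ma76}
H.~Masur: \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller
space.} Duke Math. J. \textbf{43} (1976), 623--635.
\bibitem{Mc00}
C.T.~McMullen: \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic.} Ann. of
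Math. \textbf{151} (2000), 327--357.
\bibitem{Mi07}
M.~Mirzakhani: \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered
Riemann surfaces.} Invent. Math. \textbf{167} (2007), 179--222.
\bibitem{Mi13}
M.~Mirzakhani: \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large
genus.} J. Differential Geom. \textbf{94} (2013), 267--300.
\bibitem{MZ15}
M.~Mirzakhani, P.~Zograf: \emph{Towards large genus asymptotics of intersection numbers on
moduli spaces of curves.} Geom. Funct. Anal. \textbf{25} (2015), 1258--1289.
\bibitem{MY83}
N.~Mok, S.-T.~Yau: \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and
the characterization of domains of holomorphy by curvature conditions.} Proc. Sympos. Pure
Math. \textbf{39}, Part 1, Amer. Math. Soc., 1983, 41--59.
\bibitem{Ri05}
G.~Riera: \emph{A formula for the Weil--Petersson product of quadratic differentials.}
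J. Anal. Math. \textbf{95} (2005), 105--120.
\bibitem{TT06}
L.A.~Takhtajan, L.-P.~Teo: \emph{Weil--Petersson metric on the universal Teichm\"uller space.}
Mem. Amer. Math. Soc. \textbf{183} (2006), no.~861.
\bibitem{Te09}
L.-P.~Teo: \emph{The Weil--Petersson geometry of the moduli space of Riemann surfaces.}
Proc. Amer. Math. Soc. \textbf{137} (2009), 541--552.
\bibitem{Wo85}
S.A.~Wolpert: \emph{On obtaining a positive line bundle from the Weil--Petersson class.}
Amer. J. Math. \textbf{107} (1985), 1485--1507.
\bibitem{Wo86}
S.A.~Wolpert: \emph{Chern forms and the Riemann tensor for the moduli space of curves.}
Invent. Math. \textbf{85} (1986), 119--145.
\bibitem{Wo08}
S.A.~Wolpert: \emph{Behavior of geodesic-length functions on Teichm\"uller space.}
J. Differential Geom. \textbf{79} (2008), 277--334.
\bibitem{Ya78}
S.-T.~Yau: \emph{A general Schwarz lemma for K\"ahler manifolds.} Amer. J. Math. \textbf{100}
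(1978), 197--203.
\bibitem{Ye05}
S.-K.~Yeung: \emph{Quasi-isometry of metrics on Teichm\"uller spaces.} Int. Math. Res. Not.
(2005), 239--255.
\bibitem{ZT87}
P.G.~Zograf, L.A.~Takhtajan: \emph{A local index theorem for families of
$\bar{\partial}$-operators on Riemann surfaces.} Russian Math. Surveys \textbf{42} (1987),
169--190.
\end{thebibliography}

\end{document}
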